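# Worst-Case Dynamic Orientations of Graphs and Hypergraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Orientations of small outdegree are a basic tool for sparse graphs. In 1999, Brodal and Fagerberg showed how to keep outdegree $O(\alpha)$ in a fully dynamic graph of arboricity at most $\alpha$, using $O(\alpha+\log n)$ amortized time per update. They asked whether such bounds can hold in the worst case. For constant arboricity and constant outdegree, the best worst-case time known was $O(\log^3 n)$.

We give a deterministic algorithm with outdegree $O(\alpha)$ and worst-case update time $O(\alpha+\log n)$. It extends to the hypergraph framework of Paul-Pena, Surianarayanan, Chakrabarty and Seshadhri. For rank $r$ and hyperedge degeneracy $\kappa$, it keeps outdegree $O(\kappa)$ in worst-case time $O(\kappa+r^2\log n)$.

## 1 Introduction

Many algorithms for sparse graphs first orient the edges and then inspect only the edges leaving each vertex. Paul-Pena, Surianarayanan, Chakrabarty and Seshadhri [PSCS26] recently used this method to count hypertriangles. They give each hyperedge one sink and charge the hyperedge to all its other vertices. They show that the best outdegree obtainable from a vertex ordering is governed by the subhypergraphs trimmed to vertex subsets, with repeated hyperedges retained.

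We study a dynamic problem on graphs, and use this framework to extend it to hypergraphs. Edges are inserted and deleted, and the orientation must be repaired after each update. Brodal and Fagerberg [BF99] gave an efficient amortized solution, but one update can take linear time. They asked for a worst-case counterpart (see [KKPS14] for the history). Domingues, Nguyen and Solomon [DNS26, Question 1.1] state the remaining question for constant arboricity: is constant outdegree possible with $O(\log n)$ worst-case update time?

**Main contributions.**

- **A positive answer.** We match both bounds of Brodal and Fagerberg in the worst case, for every arboricity. The algorithm is deterministic and stores the orientation explicitly.
- **Dynamic hypergraph orientations.** The same algorithm maintains sinks for hyperedges, with an outdegree bound that does not depend on the rank.

### 1.1 Definitions and Problem Statement

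Let $G=(V,E)$ be a hypergraph on $n\ge2$ vertices. Its hyperedges are distinct and have between $2$ and $r$ vertices, where $r\le n$. An *orientation* selects a *sink* in each hyperedge. The *outlist* of $v$ consists of the hyperedges that contain $v$ and have another sink. Its length is the *outdegree* $d_v^+$. For $r=2$ these are the usual notions. We do not require orientations to be acyclic.

For $S\subseteq V$, the trimmed hypergraph $G\langle S\rangle$ has vertex set $S$. It has one hyperedge $e\cap S$ for each $e\in E$ with $|e\cap S|\ge2$, and repetitions are kept. The *hyperedge degeneracy* $\kappa(G)$ is the largest minimum degree of any $G\langle S\rangle$ [PSCS26]. For a graph of arboricity $\alpha\ge1$, it is the ordinary degeneracy and lies between $\alpha$ and $2\alpha-1$.

> **Dynamic Orientation Problem**
>
> **Input:** Positive integers $n,r,\kappa$ and an online sequence of hyperedge insertions and deletions. Initially $E$ is empty, and $\kappa(G)\le\kappa$ at all times.
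>
> **Output:** After each update, the sinks and outlists of an orientation with small maximum outdegree.

### 1.2 Our Contributions Explained

**Previous works.** Table 1 lists the closest results for general graphs of arboricity at most $\alpha$. The earlier worst-case results lose either in outdegree or in time.

| Reference | Outdegree | Update cost | Guarantee |
|---|---|---|---|
| [BF99] | $O(\alpha)$ | $O(\alpha+\log n)$ | amortized |
| [HW26] | $O(\alpha)$ | $O(\alpha\log\log n)$ | amortized |
| [KKPS14] | $O(\alpha+\log n)$ | $O(\alpha\log n)$ | worst case |
| [BB17] | $O(\alpha+\log n)$ | $O(\log n)$ flips | worst case |
| [CCH+24] | $O(\alpha)$ | $O(\log^3n\log\alpha)$ | worst case |
| This paper | $O(\alpha)$ | $O(\alpha+\log n)$ | worst case |

*Table 1: Fully dynamic orientations. The algorithm of [CCH+24] adapts to the current arboricity. Ours, like that of [BF99], is given an upper bound.*

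**Conceptual Contribution: Borrowing Capacity.** We design an amortized repair procedure that can start in any state, without preprocessing. It only needs to borrow $O(\kappa/\log n)$ fractional outdegree at each vertex. When one copy of the procedure falls behind, a fresh copy handles the new updates.

**Theoretical Contribution: Nesting without a Loss in Time.** Only $O(\log n)$ copies exist at once, so their loans add up to $O(\kappa)$ at each vertex. All copies share a single time budget, which is a constant times the amortized cost of one copy.

### 1.3 Challenges and Algorithmic Ideas

Take $r$ and $\kappa$ to be constants in this overview. There are two obstacles.

- *Fine fractions are expensive.* Loans of size $1/\log n$ require splitting each edge into $\Theta(\log n)$ units. If each unit separately follows a path of length $\Theta(\log n)$, an update costs $\Theta(\log^2n)$.
- *The copies interfere.* They all edit one orientation, so one copy can spoil the progress of another.

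**Main Algorithmic Ideas.**

*Idea 1, trimming to the explored vertices:* Each copy gives labels to the vertices whose loans it has exhausted. A label rises only when the vertex has large degree in the hypergraph trimmed to its current level. Degeneracy bounds the size of that hypergraph in terms of the explored vertices alone.

*Idea 2, growing transfers:* Spare capacity moves from low labels to high labels. It leaves label $k$ in packets of size about $\min(2^k,\log n)$. The reciprocals of these sizes have a bounded sum, so moving a unit through all levels has constant amortized cost.

*Idea 3, deepest copy first:* Time always goes to the most recent copy that has work. Each copy is then behind during at most half of its life, so lifetimes shrink geometrically along the nesting.

*Idea 4, two prices for steps:* A copy can harm the next deeper copy only by splitting hyperedges into small shares. We charge a large constant for the steps that can do this, which limits their rate.

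These ideas give our main result.

> **Theorem 1.1.** There is a deterministic algorithm for the Dynamic Orientation Problem with maximum outdegree $O(\kappa)$ and worst-case update time $O(\kappa+r^2\log n)$. In particular, graphs of arboricity at most $\alpha$ can be oriented with outdegree $O(\alpha)$ in worst-case update time $O(\alpha+\log n)$.

## 2 Related work

**Dynamic orientations.** Besides the results in Table 1, random walks give efficient algorithms for forests, outerplanar graphs and $K_{2,t}$-minor-free graphs [DNS26]. Hiken and Wein [HW26] improved the amortized analysis of Brodal and Fagerberg, and further improvements followed [DGO26, DEO26]. Those improvements concern amortized time, and we do not use them.

**Fractional orientations and flows.** Splitting edges into logarithmically many units is used by Sawlani and Wang [SW20] and by Chekuri et al. [CCH+24], who also round the units to an orientation. Our labels come from push-relabel [GT88]. Small absorbing capacities keep a flow computation local in [HRW17, SW19]. Making most pushes large is the principle behind excess scaling [AO89].

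**De-amortization.** Hierarchies in which each level tolerates a small additional loss appear in worst-case expander pruning [NSW17]. Our depth bound resembles the logarithmic backlog in cup games [DS87]. We also use global rebuilding [Ove83].

## 3 Preliminaries

Logarithms have base two, and $z_+=\max(z,0)$. We may assume $\kappa\le n^r$. Table 2 fixes the parameters.

| Symbol | Value | Role |
|---|---|---|
| $\lambda$ | $\lceil\log n\rceil+1$ | bound on labels |
| $b$ | $r\lambda$ | chips per hyperedge |
| $\Delta$ | $16\kappa$ | degree threshold |
| $\sigma$ | $24\Delta$ | loans per vertex and worker |
| $\rho$ | $\lceil rb/\Delta\rceil$ | rounds per update |
| $s(k)$ | $\min(2^k,\lambda)$ | packet size at label $k$ |
| $B(k)$ | $3\Delta s(k)$ for $k\ge1$, and $B(0)=0$ | room limit at label $k$ |
| $K$ | an integer constant fixed in Lemma 5.6 | cost of a heavy step |

*Table 2: Parameters.*

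We work on a word RAM. Arrays can be created and reset in constant time by lazy initialization [AHU74, Exercise 2.12]. A deletion comes with a pointer to its hyperedge. For graphs, this pointer can instead be found in $O(\kappa)$ time by scanning two outlists. A hyperedge that is deleted and inserted again counts as a new hyperedge.

## 4 Degeneracy and Fractional Orientations

We use the following min-max theorem [PSCS26, Theorem 4.2]. Consider the orientations obtained by ordering $V$ and making the last vertex of each hyperedge its sink. The smallest maximum outdegree among them is $\kappa(G)$.

We never compute this ordering. It enters the analysis through the next lemma, which is classical for graphs.

**Lemma 4.1.** For every $S\subseteq V$,
$$\sum_{e\in E}(|e\cap S|-1)_+\le\kappa|S|.$$
Hence the degrees in $G\langle S\rangle$ sum to at most $2\kappa|S|$, and $|E|\le\kappa n$.

*Proof.* Take an optimal ordering. A hyperedge $e$ is in the outlists of all but at most one vertex of $e\cap S$. So the sum is at most $\sum_{v\in S}d_v^+\le\kappa|S|$. The consequences follow from $z\le2(z-1)$ for $z\ge2$, and from the case $S=V$. ∎

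Each hyperedge $e$ has $b$ *chips* placed on its vertices. Let $x_e(v)$ be the number at $v$, and call $v$ a *holder* of $e$ if $x_e(v)>0$. Define
$$\operatorname{load}(v)=\sum_{e\ni v}\bigl(b-x_e(v)\bigr).$$
Thus a vertex lowers its load by taking chips.

A new hyperedge has all its chips on one vertex, which is its sink. Afterwards, a vertex becomes the sink whenever it holds more than $b/2$ chips. Otherwise the sink does not change.

**Claim 4.2.** Every vertex satisfies $d_v^+\le2\operatorname{load}(v)/b$.

*Proof.* Each hyperedge in the outlist of $v$ contributes at least $b/2$ to its load. ∎

A hyperedge $e\ni v$ is *available* to $v$ if $x_e(v)<b$. In that case we choose a *donor* for $(v,e)$. This is a holder $w\ne v$, chosen with $x_e(w)\ge\lambda$ whenever such a holder exists.

**Claim 4.3.** If the donor for $(v,e)$ has fewer than $\lambda$ chips, then $v$ is already a holder of $e$.

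*Proof.* The vertices of $e$ other than $v$ then hold fewer than $r\lambda=b$ chips in total. ∎

Each vertex keeps a doubly linked list of its available hyperedges. Each hyperedge keeps two lists of holders, separating those with at least $\lambda$ chips from the rest. Finding a donor takes constant time. So does moving chips between two vertices, including any change of sink and outlists.

## 5 Maintaining the Orientation

We first give an algorithm for at most $2\kappa n$ updates. Section 5.5 removes this restriction.

An insertion adds $b$ to the load of each non-sink vertex of the new hyperedge. For each such vertex we create $b$ *debts*, each of which is simply the name of the vertex. Debts are paid by *workers* $0,1,2,\ldots$, which are the copies of our repair procedure. Workers with larger indices are called *deeper*.

### 5.1 A single worker

Worker $j$ has a queue $Q_j$ of debts and is *busy* when this queue is nonempty. There is also a queue $Q_{-1}$, whose debts are never paid.

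For every vertex $v$, the worker has a label $\ell(v)$, an amount of *room* $y(v)$, and a loan counter. All three are zero when the worker is created. Room is spare capacity that this worker may use. We write $y_j(v)$ when the worker must be named. Put
$$S_k=\{v:\ell(v)\ge k\}.$$
A vertex $v$ is *ready* if $\ell(v)=0$ or $y(v)\ge s(\ell(v))$.

A *quota* $c_j(v)$ limits the room of worker $j$ at $v$. Quotas start at zero. They belong to the index $j$ and are not reset when a worker is destroyed.

Finally, the worker has a stack of *passes*. A pass consists of a vertex, called its *owner*, and a list of $2\Delta$ distinct hyperedges, called its *entries*. The entries are initially unmarked.

The worker uses three subroutines.

- **Spend$(w,a)$.** If $\ell(w)\ge1$, subtract $a$ from $y(w)$. Otherwise $a$ will be $1$, and we take a *loan* by appending a debt of $w$ to $Q_{j-1}$. If this is the worker's $\sigma$-th loan at $w$, set $\ell(w)=1$.
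- **Reserve$(v)$.** Increase $c_j(v)$ by one. If now $\sum_i c_i(v)>6\Delta\lambda$, choose $i\notin\{j,j+1\}$ with $c_i(v)>0$ and decrease $c_i(v)$ by one. If that worker $i$ exists, replace $y_i(v)$ by $\min(y_i(v),c_i(v))$.
- **Refill$(w)$.** If $c_j(w)<B(\ell(w))$, call Reserve$(w)$. Otherwise, if fewer than $2\Delta$ hyperedges are available to $w$, set $y(w)=s(\ell(w))$; we call this a *gift*. Otherwise, push a new pass with owner $w$ whose entries are $2\Delta$ hyperedges available to $w$.

**Algorithm 1: one step of a busy worker $j$**

```
 1  if a collapse is in progress then
 2      take a vertex u of largest label
 3      ℓ(u) ← ℓ(u) − 1;  y(u) ← min(y(u), B(ℓ(u)))             ▷ demotion
 4  else if the stack is empty then
 5      v ← the first debt in Q_j
 6      if v is ready then Spend(v,1) and remove that debt      ▷ payment
 7      else Refill(v)
 8  else
 9      v ← the owner of the top pass;  k ← ℓ(v)
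10      if c_j(v) < B(k) then Reserve(v)
11      else if all entries of the top pass are marked then
12          pop the pass
13          if at least Δ of its entries are blocked then
14              if |S_{k+1}| + 1 ≤ |S_k|/4 then ℓ(v) ← k + 1    ▷ raise
15              else empty the stack and start a collapse at level k
16      else
17          e ← the first unmarked entry of the top pass
18          if e is deleted or not available to v then mark e void
19          else
20              w ← the donor for (v,e)
21              if ℓ(w) ≥ k then mark e blocked
22              else if w is not ready then Refill(w)
23              else                                            ▷ transfer
24                  a ← min(s(ℓ(w)), x_e(w))
25                  move a chips of e from w to v;  mark e used
26                  y(v) ← y(v) + a;  Spend(w,a)
```

A collapse at level $k$ remains in progress until no label exceeds $k$.

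A transfer is *full* if $a=s(\ell(w))$ in line 24, and *short* otherwise. Transfers from label $0$ are always full. By Claim 4.3, a short transfer removes one holder and creates none.

Payments, full transfers, and steps that call Reserve are *heavy* and have cost $K$. A step that starts a pass has cost $\Delta$. Every other step has cost $1$. We keep the vertices of positive label in buckets by label, and we store the sizes $|S_k|$. Each step then runs in time at most proportional to its cost.

### 5.2 Scheduling the workers

Initially only worker $0$ exists.

**Algorithm 2: processing an update**

```
1  insert or delete the hyperedge; put any new debts in a pool
2  repeat ρ times                                               ▷ one round
3      if the pool is nonempty then
4          j ← the least index such that worker j is not busy or does not exist
5          create worker j if it does not exist
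6          move Δ debts (or all, if fewer remain) from the pool to Q_j
7      while some worker is busy and this round has cost less than K²Δ do
8          run one step of the deepest busy worker j
9          if Q_j is now empty then destroy worker j+1, if it exists
```

Since $\rho\Delta\ge rb$, the pool is empty after the update. A round takes $O(K^2\Delta)=O(\kappa)$ time. The update therefore takes
$$O(rb+\rho\kappa)=O(\kappa+r^2\log n)$$
time. It remains to bound the loads. Proofs omitted from this section are in Appendix A.

**Lemma 5.1.** The schedule has the following properties.

1. The existing workers are $0,\ldots,J$ for some $J$, and all but possibly the last are busy. A worker can become busy only at the start of a round.
2. During the life of worker $j$, only workers of index at least $j-1$ take steps. Worker $j-1$ does so only when the stack of worker $j$ is empty. Only deeper workers decrease the quotas $c_j(v)$ during this life.
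3. Every queue contains at most $\sigma+\Delta$ debts of any one vertex.

Let $\operatorname{debt}(v)$ count the debts of $v$ in the pool and in all queues.

**Lemma 5.2.** The steps are well defined and preserve the following invariants for every worker $j$ and vertex $v$.

1. $|S_{k+1}|\le|S_k|/4$ for all $k\ge1$. Labels are at most $\lambda$, and $S_1$ never shrinks.
2. The owners on the stack have positive labels, strictly decreasing from bottom to top.
3. $0\le y(v)\le\min(B(\ell(v)),c_j(v))$. Also $c_i(v)\le3\Delta\lambda$ for every $i$, and $\sum_i c_i(v)\le6\Delta\lambda$.
4. $\operatorname{load}(v)+\sum_i y_i(v)\le5\Delta b+\operatorname{debt}(v)$, where the sum is over the existing workers.

These lemmas reduce the outdegree bound to a bound on $J$.

### 5.3 The cost of one worker

Fix a worker and an initial part of its life. All quantities in this subsection refer to that period.

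- $T$ is the number of rounds that start in the period, including the round that creates the worker.
- $W$ is the total cost of the worker's own steps.
- $W'$ is the total cost of the steps of deeper workers.
- $U'$ is the number of heavy steps of deeper workers. Thus $KU'\le W'$.

Constants hidden in this subsection, and in its proofs, do not depend on $K$.

The *size* of a collapse at level $k$ is the value of $|S_{k+1}|+1$ when it starts. By Lemma 4.1, a large collapse can occur only after many deletions.

**Lemma 5.3.** For each $k$, the sizes of the collapses at level $k$ sum to at most $4T/\lambda$.

Let $R$ be the number of loans taken by the worker plus the total room added by its gifts. Every vertex of $S_1$ has used up $\sigma$ loans, which is more than the average room that the worker can store there. So most of the room that it creates is used or lost.

**Lemma 5.4.** We have $\sigma|S_1|\le R=O(\Delta T+U')$. The worker takes $O(\Delta T+U')$ heavy steps.

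The other steps include the short transfers. We bound these by applying Lemma 4.1 to the holders inside $S_1$.

**Lemma 5.5.** There is an absolute integer constant $C\ge1$, independent of $K$, such that
$$W\le C(K\Delta T+W').$$

### 5.4 The number of workers

The *children* of worker $j$ are the workers of index $j+1$ created during its life. Their lives are disjoint.

**Lemma 5.6.** Let $K=4C(C+1)$. If $N\ge1$ rounds have started and worker $J$ exists, then $J\le\log N$.

*Proof.* Stop the execution at the present moment. For each worker created so far, measure $T,W,W'$ over its life up to this moment. Let $T'$ be the sum of the values $T$ of its children. We show, by induction from children to parents, that
$$W+W'\le2CK\Delta T\qquad\text{and}\qquad T'\le T/2. \tag{1}$$

Consider a worker of index $j$ and a round counted in its $T'$. Worker $j$ was busy at the end of the preceding round. By Lemma 5.1(1), it was busy during all steps of that preceding round. So that round had cost at least $K^2\Delta$, all of it spent by worker $j$ and deeper workers. Hence
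$$K^2\Delta T'\le W+W'.$$
The induction hypothesis gives $W'\le2CK\Delta T'$. With Lemma 5.5, we obtain
$$K^2\Delta T'\le W+W'\le CK\Delta T+2C(C+1)K\Delta T'
=CK\Delta T+\tfrac12K^2\Delta T'.$$
Thus $\frac12K^2\Delta T'\le CK\Delta T$. This gives $W+W'\le2CK\Delta T$ and $T'\le2CT/K\le T/2$, which proves (1).

Worker $0$ has $T=N$, and every existing worker has $T\ge1$. Applying (1) along the existing workers gives $N\ge2^J$. ∎

### 5.5 Putting everything together

*Proof of Theorem 1.1.* First suppose that there are at most $2\kappa n$ updates. Lemma 5.6 gives
$$J\le\log(2\kappa n\rho)=O(r\log n)=O(b).$$
After each update, all debts lie in $Q_{-1},\ldots,Q_J$. By Lemmas 5.1(3) and 5.2(4),
$$\operatorname{load}(v)\le5\Delta b+(\sigma+\Delta)(J+2)=O(\kappa b).$$
Claim 4.2 now gives $d_v^+=O(\kappa)$. The time bound was shown in Section 5.2.

For longer sequences, use phases of $\kappa n$ updates. At the start of a phase, freeze the current hyperedges with their sinks and start an empty instance of the algorithm. Insertions go to the new instance, and a deletion removes the hyperedge from whichever part contains it. With each update, also move one frozen hyperedge into the new instance, if any remain.

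By Lemma 4.1, no frozen hyperedge remains at the end of the phase. Each instance receives at most $2\kappa n$ updates. It always stores a subset of the current hyperedges, so its degeneracy is at most $\kappa$. The outdegree and the update time grow by only constant factors. ∎

The usual queries on an orientation now have worst-case guarantees. The second query below is the hyperedge-degree computation of [PSCS26].

**Corollary 5.7.** With the update time of Theorem 1.1, adjacency in a graph can be tested in $O(\kappa)$ time. In a hypergraph, the hyperedges meeting a given set $X\subseteq V$ can be counted in $O(\kappa|X|)$ time.

*Proof.* For adjacency, scan the two outlists. For counting, maintain for each vertex the number of hyperedges that have it as their sink. Sum these numbers over $X$. Then add the number of distinct hyperedges in the outlists of $X$ whose sinks lie outside $X$. ∎

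## 6 Conclusion

Constant outdegree can be maintained in every fully dynamic graph of constant arboricity, deterministically and in $O(\log n)$ worst-case time. The same holds for hypergraphs of constant rank and degeneracy. We have not optimized the constants, and we do not claim that $\log n$ is optimal. Natural next questions are whether sublogarithmic worst-case time is possible, and whether the same bounds can be achieved with an acyclic orientation.

## A Missing proofs

### Proofs for Section 5.2

*Proof of Lemma 5.1.*

(1) Worker $j+1$ is created only when workers $0,\ldots,j$ are busy. If worker $j$ takes a step, then no deeper worker is busy. By induction, the only deeper worker that can exist at that time is $j+1$. It is destroyed if worker $j$ stops being busy. A loan adds a debt either to $Q_{-1}$ or to the queue of a worker that is already busy. So only line 6 of Algorithm 2 can make a worker busy.

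(2) For $j\ge1$, worker $j-1$ is busy throughout the life of worker $j$. Hence no worker of smaller index runs. Worker $j-1$ runs only when $Q_j$ is empty. In that case the last step of worker $j$ was a payment, so its stack is empty. Finally, Reserve forbids workers $j-1$ and $j$ to decrease $c_j(v)$.

(3) Let $j\ge0$. Since $Q_j$ was last empty, it has received debts from the pool once, and at most $\Delta$ of them. At most one worker of index $j+1$ has existed in that time. That worker takes at most $\sigma$ loans at each vertex, because a positive label never returns to zero. The queue $Q_{-1}$ receives only the loans of worker $0$. ∎

*Proof of Lemma 5.2.*

(1) Adding a vertex to $S_1$ preserves the inequalities. A raise does so by the test in line 14. A demotion does so because it shrinks only the last nonempty set $S_k$. Collapses occur at positive levels, so $S_1$ never shrinks. If $S_k\ne\emptyset$, then $4^{k-1}\le n$, and hence $k\le\lambda$.

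(2) A pass is started only for a vertex that is not ready, and such a vertex has positive label. If the stack is nonempty, line 21 ensures that this label is smaller than that of the top owner. The label of an owner cannot change while its pass is on the stack.

(3) A quota is increased only when it is below $B(\ell(v))\le3\Delta\lambda$. So $c_j(v)+c_{j+1}(v)\le6\Delta\lambda$, and the index $i$ required by Reserve exists. It can be found in constant time from a list of the indices with positive quota at $v$.

Room is spent only at ready vertices, in amounts at most $s(\ell(v))$, so it stays nonnegative. A pass of $v$ starts with $y(v)<s(\ell(v))$. It makes at most $2\Delta$ transfers, each of size at most $s(\ell(v))$. Hence $y(v)\le B(\ell(v))$ throughout the pass. Gifts and demotions also respect this bound.

Room increases only in a step that has checked $c_j(v)\ge B(\ell(v))$. It is cut back whenever the quota falls below it. Thus $y(v)\le c_j(v)$.

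(4) We check each operation.

- An insertion increases load and debt equally. A deletion only decreases loads.
- A payment either decreases room and debt by one each, or moves a debt to another queue.
- A transfer lowers the load of $v$ by $a$ and raises its room by $a$. It raises the load of $w$ by $a$, and either lowers its room or raises its debt by $a$.
- A gift goes to a vertex of load less than $2\Delta b$. By (3), the total room at that vertex afterwards is at most $6\Delta\lambda\le3\Delta b$.
- The remaining operations leave loads and debts unchanged and do not increase room. In particular, a worker is destroyed only when its queue is empty. ∎

### Proofs for Section 5.3

Let $t$ be the number of deletions in the period. Each deletion is followed by $\rho$ rounds before the next update, so $T\ge(t-1)_+\rho$. Therefore
$$r(t-1)_+\le\Delta T/b. \tag{2}$$

*Proof of Lemma 5.3.* Consider the start of a collapse at level $k$, of size $q$. Let $A$ consist of $S_{k+1}$ and the vertex that triggered the collapse. Then $|A|=q$, and the failed test in line 14 gives $|S_k|<4q$.

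The *window* of this collapse ends when the collapse starts. It begins at the end of the previous collapse at a level at most $k$, or at the creation of the worker if there is no such collapse. At the beginning of the window, both the stack and $S_{k+1}$ are empty. During the window, $S_k$ does not shrink.

Every $v\in A$ therefore ran a whole pass at label $k$ inside the window, and this pass had at least $\Delta$ blocked entries. Choose $\Delta$ of them for each $v$. We obtain $q\Delta$ distinct pairs $(v,e)$. In each pair, $e$ was present at some time in the window. Moreover, $e$ contains $v$ and another vertex of the present set $S_k$, namely the donor that blocked it.

By Lemma 4.1, the number of these pairs in which $e$ is still present is at most
$$2\kappa|S_k|<8\kappa q=q\Delta/2.$$
So more than $q\Delta/2$ pairs involve hyperedges deleted in the window. Each hyperedge is in at most $r$ pairs, so the window contains at least $q\Delta/(2r)$ deletions. Also, some vertex is paired with more than $\Delta/2$ deleted hyperedges, which implies $t\ge2$.

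The windows of the collapses at level $k$ are disjoint. If there is any such collapse, their total size is, by (2), at most
$$\frac{2rt}{\Delta}\le\frac{4r(t-1)}{\Delta}\le\frac{4T}{b}\le\frac{4T}{\lambda}. \qquad∎$$

We record the consequences needed below. Put $\Lambda=\sum_vB(\ell(v))$, and let $D$ be the total decrease of $\Lambda$ caused by demotions.

**Claim A.1.** The sizes of all collapses sum to at most $4T$. There are at most $6T$ demotions and at most $6T+|S_1|$ raises. Moreover,
$$\Lambda\le12\Delta|S_1|\qquad\text{and}\qquad D\le96\Delta T.$$

*Proof.* The first statement follows by summing Lemma 5.3 over at most $\lambda$ levels.

When a collapse of size $q$ starts at level $k$, Lemma 5.2(1) gives $|S_{k+i}|\le q\,4^{1-i}$ for $i\ge1$. So it causes at most $4q/3$ demotions, and there are at most $6T$ in total. The number of raises equals the number of demotions plus $\sum_{k\ge2}|S_k|$, and this sum is at most $|S_1|$.

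Next,
$$\Lambda\le\sum_{k\ge1}3\Delta\,2^k\,4^{1-k}|S_1|=12\Delta|S_1|.$$

A collapse at a level with $2^k\ge\lambda$ does not change $\Lambda$. Any other collapse, of size $q$ at level $k$, decreases $\Lambda$ by at most
$$\sum_{i\ge1}3\Delta\,2^{k+i}\,q\,4^{1-i}=12\Delta\,2^kq.$$
By Lemma 5.3,
$$D\le12\Delta\cdot\frac{4T}{\lambda}\sum_{k\ge1:\,2^k<\lambda}2^k\le96\Delta T. \qquad∎$$

*Proof of Lemma 5.4.* Each vertex of $S_1$ has taken $\sigma$ loans. Hence $\sigma|S_1|\le R$, and Claim A.1 gives $\Lambda\le R/2$.

Let $P$ be the number of payments of the worker. Let $L$ be the number of times one of its quotas is decreased. A debt reaches its queue either from the pool or through a heavy step of a child. Together with Lemma 5.1(2), this gives
$$P\le\Delta T+U',\qquad L\le U'.$$

*Total room.* View each loan as creating one unit of room, which is used at once. A transfer then only moves room between vertices. Room disappears in three ways: one unit at each payment, at most one unit at each quota decrease, and at most $D$ units in total at demotions. At most $\Lambda$ units remain at the end. Hence
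$$R\le P+L+D+\Lambda.$$
Since $\Lambda\le R/2$, we get $R\le2(P+L+D)=O(\Delta T+U')$.

*Calls to Reserve.* Consider $\sum_v\bigl(B(\ell(v))-c_j(v)\bigr)_+$. It starts at zero, and each call by this worker decreases it by one. Label increases add at most $\Lambda+D$ in total, and quota decreases add at most $L$. So there are at most $\Lambda+D+L$ calls.

*Full transfers.* Those from donors of label zero take loans, so there are at most $R$ of them. For the others, define
$$\psi(k)=\sum_{i=k}^{\lambda-1}\frac1{s(i)},\qquad
\Psi=\sum_v y(v)\,\psi(\ell(v)).$$
Since $1/s(i)\le2^{-i}+1/\lambda$, we have $0\le\psi(k)\le3$.

Initially $\Psi=0$. Loans and gifts add at most $3R$ in total. A demotion from $k+1$ to $k$ leaves at most $B(k)$ room at the vertex, so it adds at most $B(k)/s(k)=3\Delta$. No other event increases $\Psi$.

A full transfer from a donor of label $k\ge1$ moves $s(k)$ units of room to a larger label. It therefore decreases $\Psi$ by at least
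$$s(k)\bigl(\psi(k)-\psi(k+1)\bigr)=1.$$
By Claim A.1, there are at most $4R+18\Delta T$ full transfers altogether.

Adding the payments, the calls to Reserve and the full transfers proves the lemma. ∎

*Proof of Lemma 5.5.* By Lemma 5.4, the heavy steps cost $O(K\Delta T+KU')=O(K\Delta T+W')$. There are at most $R$ gifts, since each adds at least one unit of room. There are at most $6T$ demotions.

Every remaining step starts a pass, marks an entry, or pops a pass. These steps cost $O(\Delta)$ per pass. To count the passes, we first bound the short transfers and the void entries. Let $S$ be the set $S_1$ at the end of the period.

*Short transfers.* Let $H_e$ be the set of holders of $e$. Track the quantity
$$\Pi=\sum_{e\in E}(|H_e\cap S|-1)_+$$
through the period. By Lemma 4.1, it starts at no more than $\kappa|S|$. Deletions do not increase it. Neither do insertions, because a new hyperedge has one holder. A short transfer by any worker does not increase it, by Claim 4.3. A full transfer by any worker increases it by at most one. A round has at most $K\Delta$ heavy steps, so the total increase is at most $K\Delta T$.

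In a short transfer by our worker, both vertices have positive labels and therefore lie in $S$. Both are holders before the transfer, and only one is afterwards. So $\Pi$ decreases by one. Our worker thus makes at most
$$\kappa|S|+K\Delta T \tag{3}$$
short transfers.

*Void entries.* Suppose an entry $e$ in a pass of $v$ is marked void. It was available to $v$ when the pass started. Since then, either $e$ was deleted or some transfer gave chips of $e$ to $v$.

Such a transfer was not made by our worker, because $v$ owns only one pass on the stack and $e$ occurs in it once. By Lemma 5.1(2), it was made by a deeper worker. Each such transfer accounts for at most one void entry of our worker, so there are at most $W'$ entries of this kind.

The owners on the stack are distinct vertices of $S$. So one deletion accounts for at most $\min(r,|S|)$ void entries. By (2), the total number of void entries is at most
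$$W'+|S|+r(t-1)_+\le W'+|S|+\Delta T. \tag{4}$$

*Passes.* Every pass falls into one of four classes.

1. It is still on the stack at the end of the period. There are at most $|S|$ such passes.
2. It is discarded when line 15 empties the stack. For a collapse at level $k$, the owners of these passes are distinct vertices of $S_{k+1}$. By Claim A.1, there are at most $4T$ such passes.
3. It is popped with at least $\Delta$ blocked entries. It then causes a raise or a collapse. By Claim A.1, there are at most $10T+|S|$ such passes.
4. It is popped with fewer than $\Delta$ blocked entries. Then more than $\Delta$ of its entries are used or void.

The first three classes cost $O(\Delta T+\Delta|S|)$. The fourth costs at most a constant times the number of transfers and void entries. Lemma 5.4 gives $\Delta|S|=O(\Delta T+U')$ and the same bound for the full transfers. Combining these bounds with (3) and (4), all passes cost $O(K\Delta T+W')$. None of the hidden constants depends on $K$. ∎
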